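\documentclass[10pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\def\ord{\operatorname{ord}\nolimits}
\def\Kl{\operatorname{Kl}\nolimits}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}

\begin{document}

\title[Sub-Weyl subconvexity in small depth]{Sub-Weyl subconvexity for Dirichlet $L$-functions to prime power moduli of small depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute $\delta>0$ such that $L(\frac12,\chi)\ll q^{1/6-\delta}$ for all primitive Dirichlet characters $\chi$ to all prime power moduli $q=p^n$ with $n\geqslant 7$, with an absolute implied constant. The $p$-adic method of exponent pairs gives a bound of this kind for $n\geqslant 85$. For $q=p^7$ our exponent is $\frac{23}{140}+\epsilon$. The proof uses an amplified form of Weyl differencing and a version of the Bombieri--Iwaniec method modulo $p^n$, in which the first spacing problem is solved by the Riemann hypothesis over finite fields.
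\end{abstract}

\maketitle

\section{Introduction and statement of results}

How large can the central value of a Dirichlet $L$-function be? For a primitive character $\chi$ modulo $q$, the Lindel\"of hypothesis predicts that
\begin{equation}
\label{Theta}
L(1/2,\chi)\ll q^{\theta+\epsilon}
\end{equation}
holds with $\theta=0$, while the functional equation gives $\theta=\frac14$. Burgess \cite{Burgess} obtained $\theta=\frac3{16}$. The Weyl exponent $\theta=\frac16$ was reached for powers of a fixed prime by Barban, Linnik and Tshudakov \cite{BLT}, for moduli with a divisor near $q^{1/3}$ by Heath-Brown \cite{HB}, for real characters by Conrey and Iwaniec \cite{CI}, and for all characters by Petrow and Young \cite{PY1,PY2}.

For the Riemann zeta-function, exponents below $\frac16$ have been known for a century; see \cite{BI,Bourgain} for the modern methods. In \eqref{Theta} they are known only for special moduli. Mili\'cevi\'c \cite[Section 6]{Mil} proved, by his theory of $p$-adic exponent pairs, that
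\begin{equation}
\label{MilBound}
L(1/2,\chi)\ll p^{7/41}q^{27/164}(\log q)^{1/2}\qquad(q=p^n,\ n\geqslant 8),
\end{equation}
with an absolute implied constant. At the cost of a larger power of $p$, he replaced $\frac{27}{164}$ by any number exceeding $\theta_0\approx0.1645$. Irving \cite{Irving} and Wu and Xi \cite{WX} have analogous results for smooth square-free moduli.

These arguments need divisors of $q$ of nearly prescribed sizes. When $q=p^n$, rounding each divisor to a power of $p$ costs a power of $p$, and \eqref{MilBound} improves on the Weyl exponent uniformly in $p$ only for $n\geqslant85$. The problem of reducing these losses is raised in \cite[Section 6]{Mil}. Our main result lowers the required depth to seven.

\begin{theorem}
\label{Main}
Let $\delta=1/25000$. For every prime $p$, every $n\geqslant7$, and every primitive Dirichlet character $\chi$ modulo $q=p^n$,
\[ L\left(\frac12,\chi\right)\ll q^{1/6-\delta}, \]
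and the implied constant is absolute.
\end{theorem}

This follows from \eqref{MilBound} and the next estimate, in which the depth is fixed and $p$ varies.

\begin{theorem}
\label{Explicit}
Let $n\geqslant7$, and put
\[ \eta_n=\frac1{256},\quad\frac1{60},\quad\frac1{120}\qquad\text{for}\qquad n\equiv0,\ 1,\ 2\pmod3, \]
respectively. Then every primitive character $\chi$ modulo $q=p^n$ satisfies
\[ L\left(\frac12,\chi\right)\ll_{n,\epsilon}q^{1/6+\epsilon}p^{-\eta_n}. \]
\end{theorem}

For example, \eqref{Theta} holds with $\theta=\frac{23}{140}\approx0.1643$ for seventh powers of primes. This is slightly smaller than the exponent $\theta_0$ which the $p$-adic $A$- and $B$-processes approach as $n\to\infty$.

\medskip

We now describe the proof. Weyl differencing with shifts divisible by a divisor $G$ of $q$, followed by Poisson summation, gives Heath-Brown's bound
\begin{equation}
\label{HBBound}
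|L(1/2,\chi)|^2\ll q^{\epsilon}\big(G+(q/G)^{1/2}\big).
\end{equation}
The first term is a diagonal contribution, and the second is the trivial bound for a two-dimensional dual sum. Write $k=\lfloor n/3\rfloor$. Each class of $n$ modulo $3$ presents its own obstacle.

If $n=3k$ and $G=p^k$, both terms in \eqref{HBBound} are of Weyl strength. A short amplifier reduces the first, and further differencing reduces the second.

If $n=3k+2$, we take $G=p^{k+1}$. The diagonal is then too large by $p^{1/3}$, so the amplifier must be longer than $p^{1/3}$. The dual sum becomes much longer as well. We recover this loss from the near orthogonality of the dual sums attached to different pairs of primes in the amplifier.

If $n=3k+1$, we take $G=p^k$ and must save more than $p^{1/6}$ in the dual sum. We cut its range into about $p^k$ lattices, each containing about $p$ terms. On each lattice, the summand is an additive character times a function from an algebraic family of about $p^2$ functions on $\mathbb F_p^2$. Deligne's theorem bounds a fourth moment over this family, and a count of integer matrices shows that its members occur with essentially the expected multiplicity in mean square.

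The ingredients have well-known ancestors. Amplification of character sums is due to Friedlander and Iwaniec \cite{FI}, and twisted mean squares over short segments of the critical line were studied by Watt \cite{Watt}. The unamplified dual sum and its evaluation appear in work of Mili\'cevi\'c and White \cite{MW} and of Miao and Zhang \cite{MZ} on moments for fixed $p$. Our use of near orthogonality is the Hal\'asz--Montgomery argument. The treatment of $n=3k+1$ is modeled on the method of Bombieri and Iwaniec \cite{BI}, in the two-dimensional form of Iwaniec and Mozzochi \cite{IM} and Heath-Brown and Huxley \cite{HBH}. Lemmas~\ref{FirstSpacing} and~\ref{SecondSpacing} correspond to their first and second spacing problems.

One would like to pass the Weyl exponent for all moduli, and this paper falls short of that goal. We prove nothing new for $n\leqslant6$, and in particular nothing for prime moduli. Nor do we improve the exponent for fixed $p$ as $n\to\infty$. The values of $\delta$ and $\eta_n$ have not been optimized.

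\medskip

We write $e(x)=e^{2\pi ix}$ and $\hat V(\xi)=\int V(x)e(-x\xi)\,\mathrm dx$. If $F$ is a power of $p$ and $x\in\mathbb Z_p$, then $e_F(x)=e(x'/F)$ for any integer $x'\equiv x\pmod F$. Fractions inside $e_F$ are understood $p$-adically. In sections~\ref{Prelim}--\ref{OneSection}, $n$ is fixed, $\epsilon>0$ is so small that $q^\epsilon\leqslant p^{1/100}$, and $p$ is large in terms of $n$ and $\epsilon$. Implied constants may depend on $n$ and $\epsilon$, and $A\preccurlyeq B$ means that $A\ll q^{C\epsilon}B$ with $C$ depending only on $n$.

\section{Preliminaries on exponential sums}
\label{Prelim}

We begin with the standard $p$-adic method of stationary phase; see \cite[Section 12.3]{IK}.

\begin{lemma}
\label{StatPhase}
Let $d\geqslant2$ and $\psi(x)=\sum_{i\geqslant0}\psi_ix^i\in\mathbb Z_p[[x]]$. The sum
\[ \sum_{x\in p\mathbb Z/p^d\mathbb Z}e_{p^d}(\psi(x)) \]
vanishes if $p\nmid\psi_1$. It has absolute value $p^{d/2}$ if $p\mid\psi_1$ and $p\nmid\psi_2$.
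\end{lemma}

The next lemma is a form of the $q$-van der Corput estimate with no hidden powers of $p$.

\begin{lemma}
\label{vdC}
Let $\nu,s\geqslant1$ and $d\geqslant2$ be integers with $f=\nu s+d\leqslant n$. Let $\kappa\in\{\frac12,-1\}$ and $c\in\mathbb Z_p^\times$. Let $\omega$ be a $p$-periodic function supported on units, with $|\omega|\leqslant1$. Suppose that, on the residue classes in the support of $\omega$, the $\mathbb Z_p$-valued function $\varphi$ satisfies
\[ \varphi(t)^2=ct^{2\kappa},\qquad\varphi(t(1+x))=\varphi(t)(1+x)^\kappa\quad(x\in p\mathbb Z_p). \]
Then, for $\alpha\in\mathbb R$, $J\geqslant1$, and every interval $I$ of length at most $J$,
\[ \sum_{t\in I}\omega(t)e(\alpha t)e_{p^f}(\varphi(t))\preccurlyeq J\left(\frac1p+\frac{p^s}J+\frac{p^{d/2}}J\right)^{2^{-\nu}}. \]
\end{lemma}

\begin{proof}
We may assume that $J\geqslant p^s$. Put $D=\min(p-1,\lfloor J/p^s\rfloor)$. If $|b(t)|\leqslant1$ and $b$ is supported in $I$, the Weyl--van der Corput inequality gives
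\[ \Big|\frac1J\sum_tb(t)\Big|^2\ll\frac1D+\max_{1\leqslant m\leqslant D}\Big|\frac1J\sum_tb(t+p^sm)\overline{b(t)}\Big|. \]
Applying this $\nu$ times, we see that the sum $E$ in the lemma satisfies
\begin{equation}
\label{Differenced}
\Big|\frac EJ\Big|^{2^\nu}\ll\frac1D+\frac1J\Big|\sum_{t\in I'}|\omega(t)|^{2^\nu}e_{p^d}(\psi(t))\Big|.
\end{equation}
Here $I'\subseteq I$ is an interval, and $p^{\nu s}\psi$ is the iterated difference of $\varphi$ with steps $p^sm_1,\dots,p^sm_\nu$, where $p\nmid m_1\cdots m_\nu$.

The Taylor coefficients of $\varphi$, and hence those of $\psi$, lie in $\mathbb Z_p$. Moreover,
\[ \psi^{(i)}(t)\equiv m_1\cdots m_\nu\,\varphi^{(\nu+i)}(t)=C_i\varphi(t)t^{-\nu-i}\pmod p\qquad(i=1,2) \]
with units $C_i$. Thus $\psi''$ is a unit. The congruence $\psi'(t)\equiv-j\pmod p$ implies that $C_1^2ct^{2\kappa-2\nu-2}\equiv j^2$, so it has at most $2\nu+4$ solutions modulo $p$. By Lemma~\ref{StatPhase},
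\[ \sum_{t\bmod p^d}|\omega(t)|^{2^\nu}e_{p^d}(\psi(t)+jt)\ll p^{d/2} \]
for every $j$. Completion bounds the sum in \eqref{Differenced} by $O(Jp^{-d/2}+p^{d/2}\log p)$, and the lemma follows since $d\geqslant2$.
\end{proof}

For $x\in\mathbb F_p$, let $\Kl(x)=\sum_{t\in\mathbb F_p^\times}e_p(t+x/t)$. We need the following standard consequence of the work of Deligne and Katz.

\begin{lemma}
\label{DeligneKatz}
Let $\Phi\in\mathbb F_p(\theta)$ be nonconstant, let $C\in\mathbb F_p[\theta]$, and suppose that both have degree at most $10$. Then
\[ \sum_{\theta\in\mathbb F_p,\ \Phi(\theta)\neq\infty}\leg{C(\theta)}p\Kl(\Phi(\theta))\ll p. \]
\end{lemma}

\begin{proof}
By \cite[Theorems 4.1.1 and 11.1]{Katz}, $-\Kl$ is the trace function of a lisse sheaf on $\mathbb G_m$ of rank $2$, pure of weight $1$, with Swan conductors at most $1$ and geometric monodromy group $\mathrm{SL}_2$. This group is connected, so the pullback by $\Phi$ is geometrically irreducible, and so is its twist by a Kummer sheaf. Assuming $C\neq0$, consider this twist on the affine line with the zeros and poles of $\Phi$ and the zeros of $C$ removed. Then $H^0_c=H^2_c=0$, and the Euler--Poincar\'e formula gives $\dim H^1_c\ll1$. Now apply \cite[Th\'eor\`eme 3.3.1]{Deligne}.
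\end{proof}

\section{Amplified \texorpdfstring{$A$}{A}-process}
\label{ASection}

Let $\chi$ be primitive modulo $q=p^n$, where $n\geqslant7$. Let $V$ be a smooth real function supported in $[1,2]$ with $V^{(j)}\ll_j1$, and put
\[ S=\sum_m\chi(m)V\Big(\frac mN\Big),\qquad\tfrac12\leqslant N\leqslant q^{1/2+\epsilon}. \]
This section and the next two are devoted to the following estimate.

\begin{theorem}
\label{CharSum}
We have $S\preccurlyeq N^{1/2}q^{1/6}p^{-\eta_n}$.
\end{theorem}

We factor $q=GF$, where
\[ (G,F)=\begin{cases}(p^k,p^{2k}),&n=3k,\\(p^k,p^{2k+1}),&n=3k+1,\\(p^{k+1},p^{2k+1}),&n=3k+2.\end{cases} \]
In every case $F\mid pG^2$, and $F\mid G^2$ unless $n=3k+1$. By Postnikov's formula \cite{Postnikov} (see \cite[Section 6]{Mil}), there is an $a\in\mathbb Z_p^\times$ such that
\begin{equation}
\label{Postnikov}
\chi(1+x)=e_q\big(a\log_p(1+x)\big)\qquad(x\in p\mathbb Z_p).
\end{equation}
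For $h,r\in\mathbb Z_p$ and $t\in\mathbb Z_p^\times$, define
\begin{gather*}
K(h,r)=\sum_{u\bmod F}\chi(u+Gh)\overline{\chi(u)}e_F(ru),\\
\mathcal K(t)=\sum_{z\in\mathbb Z_p,\ z^2=at}\leg zFe_F\Big(2z+\frac{G^2z^3}{12a^2}\Big),
\end{gather*}
where $(\frac{\cdot}F)$ is the Jacobi symbol. We set $\mathcal K(t)=0$ for $p\mid t$.

\begin{lemma}
\label{Complete}
Suppose that $h$ is an integer with $0<|h|<F/p$. Then $K(h,r)=0$ unless $\ord_pr=\ord_ph$, and $|K(h,r)|\leqslant2(Fp^{\ord_ph})^{1/2}$. If $p\nmid hr$, then
\[ K(h,r)=\varepsilon_FF^{1/2}e_F(-Ghr/2)\,\mathcal K(hr), \]
where $\varepsilon_F\in\{1,i\}$ depends only on $F$.
\end{lemma}

\begin{proof}
Replace $u$ by $u-Gh/2$ and use \eqref{Postnikov}. Since $q\mid G^5$, we obtain
\[ K(h,r)=e_F(-Ghr/2)\sum_{u\bmod F,\ p\nmid u}e_F\Big(\frac{ah}u+ru+\frac{aG^2h^3}{12u^3}\Big). \]
The cubic term depends only on $u\bmod p$, and it disappears if $p\mid h$.

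If $p\nmid hr$, the substitution $u\mapsto u/r$ turns the phase into $at/u+u+aG^2t^3/12u^3$, with $t=hr$. By Lemma~\ref{StatPhase}, only the classes $u\equiv z\pmod p$ with $z^2=at$ contribute. For $u=z(1+x)$ with $x\in p\mathbb Z_p$, we have $at/u+u=2z+zy^2$, where $y=x(1+x)^{-1/2}$. As $x$ runs over $p\mathbb Z/F\mathbb Z$, so does $y$, and the resulting Gauss sum equals $\varepsilon_F(\frac zF)F^{1/2}$. This proves the formula.

In the remaining cases, cancel the largest power of $p$ dividing both $h$ and $r$. The modulus is still at least $p^2$, and the other assertions follow from Lemma~\ref{StatPhase}.
\end{proof}

For positive integers $\ell,\ell'$ prime to $p$, let
\[ T(\ell,\ell')=\sum_{\ell m\equiv\ell'm'\bmod G}\chi(\ell m)\overline{\chi(\ell'm')}V\Big(\frac mN\Big)V\Big(\frac{m'}N\Big). \]
If $\mathcal L$ is a finite set of such integers, then $|\mathcal L|S=\sum_{\ell\in\mathcal L}\overline{\chi(\ell)}\sum_m\chi(\ell m)V(m/N)$. Grouping terms according to $\ell m\bmod G$ and applying the Cauchy--Schwarz inequality, we get
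\begin{equation}
\label{Cauchy}
|S|^2\leqslant\frac G{|\mathcal L|^2}\sum_{\ell,\ell'\in\mathcal L}|T(\ell,\ell')|.
\end{equation}

\begin{lemma}
\label{Dual}
Let $1\leqslant\Lambda\leqslant p^{2/5}$, $H=4\Lambda N/G$, and $R=q^\epsilon\Lambda F/N$. There is a probability measure $\varpi$ on $\mathbb R^2$ such that, for all coprime $\ell,\ell'\in[\Lambda,2\Lambda]$,
\[ T(\ell,\ell')\preccurlyeq\frac N\Lambda\Big(1+F^{-1/2}\int|\Sigma_{\ell,\ell'}(\beta)|\,\mathrm d\varpi(\beta)\Big), \]
where
\[ \Sigma_{\ell,\ell'}(\beta)=\sum_{|h|\leqslant H}\sum_{|r|\leqslant R}\mathcal K\Big(\frac{hr}{\ell\ell'}\Big)e\big(\alpha_{\ell,\ell'}hr+\beta_1h+\beta_2r\big). \]
The real numbers $\alpha_{\ell,\ell'}$ do not depend on $h,r,\beta$, and $\alpha_{1,1}=-\frac12-\frac G{2F}$.
\end{lemma}

\begin{proof}
Write $u=\ell'm'$, $\ell m=u+Gh$, and $c=\ell\ell'$. Then $|h|\leqslant H<F/p$, and the terms with $h=0$ contribute $O(N/\Lambda)$. For fixed $h\neq0$, the variable $u$ is subject to $u\equiv0\pmod{\ell'}$ and $u\equiv-Gh\pmod\ell$. Poisson summation modulo $cF$ turns the sum over $u$ into
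\[ \frac1F\sum_{r\in\mathbb Z}K\Big(h,\frac rc\Big)e\Big(-\frac{Ghr\overline{F\ell'}}\ell\Big)\int_0^{2N/\Lambda}V\Big(\frac{cy+Gh}{\ell N}\Big)V\Big(\frac{\ell y}N\Big)e\Big(-\frac{ry}F\Big)\,\mathrm dy, \]
where the bar denotes an inverse modulo $\ell$. The terms with $|r|>R$ are negligible by repeated integration by parts. By Lemma~\ref{Complete}, the terms with $p\mid hr$ contribute in total
\[ \ll\frac N{\Lambda F}\sum_{j\geqslant1}\frac{HR}{p^{2j}}(Fp^j)^{1/2}\preccurlyeq\frac{N\Lambda F^{1/2}}{Gp^{3/2}}\leqslant\frac{N\Lambda}p\leqslant\frac N\Lambda. \]
In the other terms, we insert the evaluation of $K$ and write
\[ V\Big(\frac{cy+Gh}{\ell N}\Big)=\ell N\int\hat V(\ell N\xi)e\big(\xi(cy+Gh)\big)\,\mathrm d\xi. \]
The bound $\ell N\hat V(\ell N\xi)\ll\Lambda N(1+\Lambda N|\xi|)^{-2}$ is independent of $\ell$ and $\ell'$. The lemma follows with $\beta=(G\xi,-y/F)$. For the last assertion, note that $e_F(-Gt/2)=e(-t/2-Gt/2F)$ for $t\in\mathbb Z$.
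\end{proof}

Taking $\mathcal L=\{1\}$ and $\Lambda=1$ gives
\begin{equation}
\label{Unamplified}
\frac{|S|^2}N\preccurlyeq G+\frac G{F^{1/2}}\sup_\beta|\Sigma_{1,1}(\beta)|.
\end{equation}
Now suppose that $F\leqslant G^2$. Since $\mathcal K(0)=0$, we have $\Sigma_{\ell,\ell'}\ll HR$, and
\begin{equation}
\label{HR}
HR=4q^\epsilon\Lambda^2F/G.
\end{equation}
In particular, $T(\ell,\ell)=T(1,1)\preccurlyeq N$. Taking for $\mathcal L$ the set of primes in $[\Lambda,2\Lambda]$, where $2\leqslant\Lambda\leqslant p^{2/5}$, we deduce from \eqref{Cauchy} that
\begin{equation}
\label{Amplified}
\frac{|S|^2}N\preccurlyeq\frac G\Lambda+\frac G{F^{1/2}\Lambda^3}\sup_\beta\sum_{\substack{\ell,\ell'\in\mathcal L\\\ell\neq\ell'}}|\Sigma_{\ell,\ell'}(\beta)|.
\end{equation}

\section{Depths \texorpdfstring{$n=3k$ and $n=3k+2$}{n=3k and n=3k+2}}

In this section $F\mid G^2$, so \eqref{Amplified} applies and the cubic term in $\mathcal K$ is absent.

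\begin{proof}[Proof of Theorem~\ref{CharSum} for $n=3k$, $k\geqslant3$]
For fixed $h$ prime to $p$, the sum over $r$ in $\Sigma_{\ell,\ell'}$ splits into two sums, one for each branch of the square root. Both are of the kind treated in Lemma~\ref{vdC}, with $\kappa=\frac12$, $f=2k$, and $J=2R\geqslant p^{k/2}$. Choose
\[ (\nu,s,d)=\begin{cases}(4,\frac{k-1}2,2),&k\text{ odd},\\(5,1,3),&k=4,\\(4,\frac{k-2}2,4),&k\geqslant6\text{ even}.\end{cases} \]
Then $p^s$ and $p^{d/2}$ are at most $Jp^{-1/2}$, so $\Sigma_{\ell,\ell'}\preccurlyeq HRp^{-1/64}$. By \eqref{HR} and \eqref{Amplified},
\[ |S|^2/N\preccurlyeq p^k/\Lambda+\Lambda p^{k-1/64}. \]
The choice $\Lambda=p^{1/128}$ gives $S\preccurlyeq N^{1/2}q^{1/6}p^{-1/256}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CharSum} for $n=3k+2$, $k\geqslant2$]
Take $\Lambda=p^{7/20}$, and put $X=HR=4q^\epsilon\Lambda^2p^k$. For fixed $\beta$,
\[ \Sigma_{\ell,\ell'}=\sum_{0<|t|\leqslant X}b(t)\mathcal K\Big(\frac t{\ell\ell'}\Big)e(\alpha_{\ell,\ell'}t), \]
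where $b(t)\preccurlyeq1$ does not depend on $\ell,\ell'$. Fix a Schwartz function $U\geqslant0$ with $U\geqslant1$ on $[-1,1]$ and $\hat U$ supported in $[-1,1]$. Write each $|\Sigma_{\ell,\ell'}|$ as $\Sigma_{\ell,\ell'}$ times a unimodular number, and apply the Cauchy--Schwarz inequality in $t$. This gives
\begin{equation}
\label{Halasz}
\Big(\sum_{\ell\neq\ell'}|\Sigma_{\ell,\ell'}|\Big)^2\preccurlyeq X\sum_{\ell_1\neq\ell_1'}\sum_{\ell_2\neq\ell_2'}|\mathcal C|,\qquad\mathcal C=\sum_tU\Big(\frac tX\Big)Q(t)e(\gamma t),
\end{equation}
where $Q(t)=\mathcal K(t/c_1)\overline{\mathcal K(t/c_2)}$, $c_i=\ell_i\ell_i'$, and $\gamma=\alpha_{\ell_1,\ell_1'}-\alpha_{\ell_2,\ell_2'}$.

There are $O(\Lambda^2)$ terms with $c_1=c_2$, and for these $\mathcal C\ll X$. Otherwise $c_1\not\equiv c_2\pmod p$, because $4\Lambda^2<p$. Then $Q=0$ unless $c_1/c_2=\rho^2$ with $\rho\in\mathbb Z_p^\times$. In that case $1-\rho$ and $1+\rho$ are units, and for $p\nmid t$,
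\[ Q(t)=\sum_\pm\leg{\pm\rho}p\sum_{z^2=at/c_1}e_F\big(2(1\mp\rho)z\big). \]
It follows that
\[ \tilde Q(j):=\sum_{t\bmod F}Q(t)e_F(jt)=\sum_\pm\leg{\pm\rho}p\sum_{z\bmod F,\ p\nmid z}e_F\Big(2(1\mp\rho)z+\frac{jc_1z^2}a\Big). \]
By Lemma~\ref{StatPhase}, the inner sum vanishes if $p\mid j$. If $p\nmid j$, the same lemma allows us to include the multiples of $p$, and the inner sum equals
\[ \varepsilon_FF^{1/2}\leg{ac_1j}pe_F\Big(-\frac{a(1\mp\rho)^2}{c_1j}\Big). \]

By Poisson summation,
\[ \mathcal C=\frac XF\sum_j\tilde Q(j)\hat U\Big(X\Big(\frac jF-\gamma\Big)\Big). \]
Here $j$ lies in an interval of length $J=2F/X\asymp p^{k+3/10}q^{-\epsilon}$. We remove the weight by summation by parts and use Lemma~\ref{vdC} with $\kappa=-1$ and $(\nu,s,d)=(2,k-1,3)$. Since $k\geqslant2$,
\[ \mathcal C\preccurlyeq F^{1/2}\big(p^{-1}+p^{-13/10}+p^{6/5-k}\big)^{1/4}\ll F^{1/2}p^{-1/5}. \]
Hence \eqref{Halasz} gives
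\[ \sum_{\ell\neq\ell'}|\Sigma_{\ell,\ell'}|\preccurlyeq\Lambda X+\Lambda^2X^{1/2}F^{1/4}p^{-1/10}. \]
Inserting this in \eqref{Amplified}, we find that
\[ |S|^2/N\preccurlyeq G/\Lambda+F^{1/2}+G^{1/2}F^{1/4}p^{-1/10}\ll p^{k+13/20}=q^{1/3}p^{-1/60}.\qedhere \]
\end{proof}

\section{Depth \texorpdfstring{$n=3k+1$}{n=3k+1}}
\label{OneSection}

Now $k\geqslant2$, $G=p^k$, and $F=pG^2$. Put $M=N/G$. We must show that
\begin{equation}
\label{GoalOne}
S\preccurlyeq(NG)^{1/2}p^{3/20}.
\end{equation}
This is trivial for $M\leqslant1$. The following lemma proves it for $M\leqslant p^{9/10}$.

\begin{lemma}
\label{Short}
If $1\leqslant M<p$, then $S\preccurlyeq(NG)^{1/2}M^{1/6}$.
\end{lemma}

\begin{proof}
Average over the shifts $m=x+Gt$ with $1\leqslant t\leqslant M$, and remove $V$ by Fourier inversion. This gives
\begin{equation}
\label{Shifted}
S\ll\frac1M\sum_{\substack{0\leqslant x\leqslant2N\\p\nmid x}}\Theta_x,\qquad\Theta_x=\sup_\alpha\Big|\sum_{1\leqslant t\leqslant M}\chi\Big(1+\frac{Gt}x\Big)e(\alpha t)\Big|.
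\end{equation}
Fix a unit class $x_0\bmod p$. Let $\mathcal X$ be the set of all $x=x_1+Gy$ with $0\leqslant x_1<G$, $x_1\equiv x_0\pmod p$, and $0\leqslant y\leqslant2M$. Define $\beta_x\in\mathbb R/\mathbb Z$ by $e(\beta_x)=e_{p^{k+1}}(-a/2x^2)$. By \eqref{Postnikov}, we have $\Theta_x=\Theta(\beta_x)$ for $x\in\mathcal X$, where
\[ \Theta(\beta)=\sup_\alpha\Big|\sum_{1\leqslant t\leqslant M}e_p\Big(\frac{at^3}{3x_0^3}\Big)e(\alpha t+\beta t^2)\Big|. \]

Divide $\mathbb R/\mathbb Z$ into $\lceil M^2\rceil$ equal intervals $I$, and let $\Theta(I)=\sup_{\beta\in I}\Theta(\beta)$. The quadratic Vinogradov system in six variables of size at most $M$ has $O(M^{3+\epsilon})$ solutions. So the two-dimensional large sieve, applied to the cube of the last sum, gives $\sum_I\Theta(I)^6\preccurlyeq M^6$. By H\"older's inequality,
\begin{equation}
\label{ThetaTwo}
\sum_I\Theta(I)^2\preccurlyeq M^{10/3}.
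\end{equation}

Let $Z(I)$ count the $x\in\mathcal X$ with $\beta_x\in I$. We have $\beta_{x_1+Gy}=\beta_{x_1}+cy/p$, where $c$ is an integer with $c\equiv a/x_0^3\pmod p$. Using the Fej\'er kernel, we obtain
\[ \sum_IZ(I)^2\ll\frac1{M^2}\sum_{|j|\leqslant M^2}|W_j|^2\min\Big(M,\Big\|\frac{cj}p\Big\|^{-1}\Big)^2,\qquad W_j=\sum_{x_1}e(j\beta_{x_1}). \]
Here $W_0=p^{k-1}$. If $\ord_pj=1$, then $W_j=0$ by Lemma~\ref{StatPhase} with $d=k$. If $p\nmid j$, we complete $W_j$ modulo $p^{k+1}$. By the same lemma, the complete sums are at most $p^{(k+1)/2}$ and vanish unless the frequency lies in one class modulo $p$. Thus $W_j\ll p^{(k-1)/2}\log p$. As $M^2<p^2$, there are no other cases, and
\[ \sum_IZ(I)^2\preccurlyeq p^{2k-2}+\frac{p^{k-1}}{M^2}\Big(1+\frac{M^2}p\Big)pM\ll p^{2k-2}. \]
Together with \eqref{ThetaTwo}, this gives $\sum_{x\in\mathcal X}\Theta_x\preccurlyeq p^{k-1}M^{5/3}$. Summing over $x_0$ in \eqref{Shifted}, we get $S\preccurlyeq GM^{2/3}$, as claimed.
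\end{proof}

For the rest of the section we assume that $M>p^{9/10}$, and we use \eqref{Unamplified}. Thus
\begin{equation}
\label{Sizes}
H=4M\ll q^\epsilon p^{(k+1)/2},\qquad R=\frac{q^\epsilon p^{k+1}}M,\qquad P:=\frac{HR}G=4q^\epsilon p.
\end{equation}
The factor $e(\alpha_{1,1}hr)$ in $\Sigma_{1,1}$ equals $(-1)^{hr}e(-2q^\epsilon hr/HR)$. The sign is a linear combination of four characters of $\mathbb Z^2$. On the range of summation, the second factor agrees with a smooth function of $(h/H,r/R)$ whose Fourier transform has $L^1$-norm $\preccurlyeq1$. Therefore \eqref{GoalOne} will follow once we prove that
\begin{equation}
\label{GoalSigma}
\Sigma:=\sum_{|h|\leqslant H}\sum_{|r|\leqslant R}\mathcal K(hr)e(\beta_1h+\beta_2r)\preccurlyeq p^{k+4/5}
\end{equation}
uniformly in $\beta$.

\medskip

We first decompose $\Sigma$ into sums over lattices. Let $u$ run over representatives of $(\mathbb Z/G\mathbb Z)^\times$, and put
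\[ \Gamma_u=\{w=(h,r)\in\mathbb Z^2:ah\equiv u^2r\bmod G\}. \]
This lattice has index $G$. A pair $(w,z)$ with $p\nmid hr$ and $z^2=ahr$ determines $u\equiv z/r\pmod G$, and then $w\in\Gamma_u$. Conversely, for $w\in\Gamma_u$ with $p\nmid r$, exactly one root $z$ satisfies $z\equiv ur\pmod G$.

On $\Gamma_u$, consider the $\mathbb Z_p$-valued linear forms
\[ \mu_u(w)=ur,\qquad\mu_u^*(w)=\frac{ah/u-ur}G,\qquad\sigma_u(w)=\frac{ah}u+ur. \]
We have $4z^2=\sigma_u^2-G^2(\mu_u^*)^2$ and $2z\equiv\sigma_u\equiv2\mu_u\pmod p$. Expanding the square root, we find that
\[ 2z+\frac{G^2z^3}{12a^2}\equiv\sigma_u+G^2\Big(\frac{\mu_u^3}{12a^2}-\frac{(\mu_u^*)^2}{4\mu_u}\Big)\pmod F. \]
Consequently, with $\|w\|=\max(|h|/H,|r|/R)$,
\begin{equation}
\label{Blocks}
\Sigma=\sum_u\sum_{\substack{w\in\Gamma_u\\\|w\|\leqslant1}}\leg{\mu_u(w)}pe_p\Big(\frac{\mu_u(w)^3}{12a^2}-\frac{\mu_u^*(w)^2}{4\mu_u(w)}\Big)\psi_u(w).
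\end{equation}
Here $\psi_u$ is a character of $\Gamma_u$, and terms with $p\mid\mu_u(w)$ are read as zero.

Let $\lambda_1\leqslant\lambda_2$ be the successive minima of $\Gamma_u$ for $\|\cdot\|$, so that $\lambda_1\lambda_2\asymp1/P$. Choose a basis $w_1,w_2$ with $\|w_i\|=\lambda_i$ and $\det(w_1,w_2)=G$, and use it to identify $\Gamma_u$ with $\mathbb Z^2$. By Cramer's rule,
\begin{equation}
\label{Cramer}
\|x_1w_1+x_2w_2\|\leqslant1\quad\Longrightarrow\quad|x_1|\leqslant2P\lambda_2,\quad|x_2|\leqslant2P\lambda_1.
\end{equation}
In these coordinates, $\mu_u$ and $\mu_u^*$ reduce to linear forms on $\mathbb F_p^2$ with determinant
\[ \mu_u(w_1)\mu_u^*(w_2)-\mu_u(w_2)\mu_u^*(w_1)=-a. \]

For $Y\in2^{\mathbb Z}$, let $\mathcal U_Y$ be the set of $u$ with $Y\leqslant P\lambda_1<2Y$. It is empty unless $Y\ll P^{1/2}$. By \eqref{Sizes}, every nonzero vector in $G\mathbb Z^2$ has norm $\gg p^{-1/10}q^{-\epsilon}$, so $w_1\notin G\mathbb Z^2$. Hence $w_1=p^j(h,r)$ with $0\leqslant j<k$ and $p\nmid hr$. Such a vector lies in $\Gamma_u$ for at most $2p^j$ values of $u$, whence
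\begin{equation}
\label{UY}
|\mathcal U_Y|\ll\sum_{j\geqslant0}p^j\frac{(Y/P)^2HR}{p^{2j}}\ll\frac{GY^2}P.
\end{equation}
If $Y<1$, each inner sum in \eqref{Blocks} has $O(P/Y)$ terms by \eqref{Cramer}. So all $Y<1$ together contribute $O(G)$ to $\Sigma$.

Now fix $Y\geqslant1$. By \eqref{Cramer}, for all $u\in\mathcal U_Y$ the vectors with $\|w\|\leqslant1$ have coordinates in a single box
\[ \mathcal B=\{x\in\mathbb Z^2:|x_1|\leqslant X_1,\ |x_2|\leqslant X_2\},\qquad X_1\asymp P/Y,\quad X_2=4Y\leqslant X_1. \]
Given a nonzero linear form $\mu$ on $\mathbb F_p^2$, choose a form $\mu^*$ with $\det(\mu,\mu^*)=-a$, and set
\[ \mathcal M(\mu)=\sup_{\xi\in\mathbb R^2}\Big|\sum_{x\in\mathcal B,\ \mu(x)\neq0}\leg{\mu(x)}pe_p\Big(\frac{\mu(x)^3}{12a^2}-\frac{\mu^*(x)^2}{4\mu(x)}\Big)e(\xi\cdot x)\Big|. \]
Adding a multiple of $\mu$ to $\mu^*$ changes the phase by a linear form, so $\mathcal M(\mu)$ does not depend on the choice. Detecting $|h|\leqslant H$ and $|r|\leqslant R$ by additive characters, we see that the contribution $\Sigma_Y$ of $\mathcal U_Y$ to \eqref{Blocks} satisfies
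\begin{equation}
\label{SigmaY}
\Sigma_Y\preccurlyeq\sum_\mu\mathcal N(\mu)\mathcal M(\mu),\qquad\mathcal N(\mu)=\#\{u\in\mathcal U_Y:\mu_u\equiv\mu\bmod p\}.
\end{equation}
The next two lemmas estimate $\mathcal M$ and $\mathcal N$.

\begin{lemma}[First spacing problem]
\label{FirstSpacing}
We have $\sum_\mu\mathcal M(\mu)^4\preccurlyeq p^4X_1^2$.
\end{lemma}

\begin{proof}
Note that $|\mathcal B|\asymp P$ and $X_1^2\gg p$. The $p-1$ forms proportional to $x_1$ trivially contribute $\preccurlyeq p^5$. Every other form is $\mu(x)=\lambda[x]$, where $[x]=\theta x_1+x_2$, $\theta\in\mathbb F_p$, and $\lambda\in\mathbb F_p^\times$. For it we may take $\mu^*(x)=ax_1/\lambda$. Up to a constant sign, the summand in $\mathcal M(\mu)$ is $g_{\theta,t}(x)e(\xi\cdot x)$ with $t=\lambda^3$, where
\[ g_{\theta,t}(x)=\leg{[x]}pe_p\Big(\frac{t[x]^3}{12a^2}-\frac{a^2x_1^2}{4t[x]}\Big), \]
and $g_{\theta,t}(x)=0$ if $[x]=0$.

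The Dirichlet kernel of $\mathcal B$ has $L^{4/3}$-norm $O(|\mathcal B|^{1/4})$. Hence a trigonometric polynomial $E$ with frequencies in $\mathcal B$ satisfies $\|E\|_\infty^4\ll|\mathcal B|\,\|E\|_4^4$. Each $t$ arises at most three times, so by positivity the remaining forms contribute
\begin{equation}
\label{Parallelograms}
\ll P\sum_{x,y,y'}\Big|\sum_{\theta\in\mathbb F_p}\sum_{t\in\mathbb F_p^\times}g_{\theta,t}(x)\overline{g_{\theta,t}(x+y)g_{\theta,t}(x+y')}g_{\theta,t}(x+y+y')\Big|,
\end{equation}
where all four arguments lie in $\mathcal B$.

Call $(x,y,y')$ degenerate if $\det(x,v)\equiv0\pmod p$ for some $v\in\{y,y',y+y'\}$. Since $\det(x,v)\ll P$, this determinant then takes $\preccurlyeq1$ values. For each value, the divisor bound gives $\preccurlyeq X_1X_2$ pairs $(x,v)$ with $x_1v_2\neq0$, and $\preccurlyeq X_1^2$ pairs with $x_1v_2=0$. So there are $\preccurlyeq pX_1^2$ degenerate triples, and they contribute $\preccurlyeq p^4X_1^2$ to \eqref{Parallelograms}.

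For a nondegenerate triple, the double sum in \eqref{Parallelograms} equals
\begin{equation}
\label{Generic}
\sum_{\theta:\ C(\theta)\neq0}\leg{C(\theta)}p\sum_{t\in\mathbb F_p^\times}e_p\big(tA(\theta)+B(\theta)/t\big).
\end{equation}
Here, with $v$ running over $x,\ x+y,\ x+y',\ x+y+y'$ and with the signs $+,-,-,+$,
\[ A(\theta)=\frac{[y][y'][2x+y+y']}{4a^2},\qquad B(\theta)=-\frac{a^2}4\sum_v\pm\frac{v_1^2}{[v]},\qquad C(\theta)=\prod_v[v]. \]
We claim that $\Phi=AB$ is nonconstant. As a rational function on the projective line of forms $\mu$, it is
\[ \Phi=-\frac{\mu(y)\mu(y')\mu(2x+y+y')}{16a^2}\sum_v\pm\frac{\mu^*(v)^2}{\mu(v)}. \]
This expression is independent of the choice of $\mu^*$, because $\sum_v\pm v=0$. Consider the point at which $\mu(x)=0$, and choose $\mu^*$ regular near it. At this point $\mu^*(x)\neq0$, and $\mu(y)\mu(y')\mu(y+y')\neq0$ by nondegeneracy. So the term $v=x$ has a pole, the other terms do not, and the factor in front is nonzero. This proves the claim, and also shows that $A\neq0$.

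The at most three zeros of $A$ contribute $O(p)$ to \eqref{Generic}. For all other $\theta$ the sum over $t$ is $\Kl(\Phi(\theta))$. By Lemma~\ref{DeligneKatz}, \eqref{Generic} is $O(p)$. The nondegenerate triples therefore contribute $O(P^4p)\preccurlyeq p^5$ to \eqref{Parallelograms}.
\end{proof}

\begin{lemma}[Second spacing problem]
\label{SecondSpacing}
We have $\sum_\mu\mathcal N(\mu)^2\preccurlyeq p^{2k-2}+p^{2k}/M^2$.
\end{lemma}

\begin{proof}
We count pairs $u,u'\in\mathcal U_Y$ for which $\mu_u$ and $\mu_{u'}$ agree modulo $p$ in the chosen coordinates. Let $E$ and $E'$ be the matrices whose columns are the chosen bases, and write
\[ \gamma=E'E^{-1}=p^{-i}\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad AD-BC=p^{2i}, \]
with integers $A,B,C,D$ and with $0\leqslant i\leqslant k$ minimal. The two lattices have comparable successive minima, so
\[ A,D\ll p^i,\qquad B\ll p^iH/R,\qquad C\ll p^iR/H. \]
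Since $\Gamma_{u'}=\gamma\Gamma_u$, the pair $(\gamma,u)$ determines $u'$ up to sign. Our condition reads
\begin{equation}
\label{Coincidence}
\mu_{u'}(\gamma w)\equiv\mu_u(w)\pmod p\qquad(w\in\Gamma_u).
\end{equation}

Let $\rho$ be any integer with $\rho\equiv u^2/a\pmod G$. Then $(\rho,1)\in\Gamma_u$, and $\rho\bmod G$ determines $u$ up to sign. Note that $\mu_u(w)^2\equiv ahr\pmod p$ on $\Gamma_u$. Squaring \eqref{Coincidence} at $w=(\rho,1)$, we find that
\begin{equation}
\label{Quadratic}
h'=\frac{A\rho+B}{p^i}\in\mathbb Z,\qquad r'=\frac{C\rho+D}{p^i}\in\mathbb Z,\qquad h'r'\equiv\rho\pmod p.
\end{equation}

Suppose first that $i\geqslant1$. Then $(B,D)\equiv-\rho(A,C)\pmod p$, so $(A,C)\not\equiv0\pmod p$ by the minimality of $i$. Also $Ar'-Ch'=p^i$, and $h'$ and $r'$ are units. It follows that $A,B,C,D$ are all prime to $p$. Taking $w=(G,0)$ in \eqref{Coincidence} gives $p\mid p^{k-i}C$, so $i\leqslant k-1$.

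There are $O(p^{2i})$ choices of $A$ and $D$, and then $\preccurlyeq1$ choices of $B$ and $C$, since $BC=AD-p^{2i}\neq0$. Given the matrix, \eqref{Quadratic} determines $\rho$ modulo $p^i$. On writing $\rho=\rho_0+p^it$, the last condition in \eqref{Quadratic} becomes a quadratic congruence for $t\bmod p$ with leading coefficient $AC$. So there are at most $2p^{k-i-1}$ choices of $\rho\bmod G$. The number of pairs with $i\geqslant1$ is therefore
\[ \preccurlyeq\sum_{i=1}^{k-1}p^{2i}p^{k-i-1}\ll p^{2k-2}. \]

Now suppose that $i=0$. There are $O(1)$ matrices with $BC\neq0$. If $BC=0$, then $A=D=\pm1$, and \eqref{Quadratic} forces $p\mid B$ and $p\mid C$. By \eqref{Sizes}, $H/R\preccurlyeq1$ and $R/H\preccurlyeq p^{k+1}/M^2$. Hence there are $\preccurlyeq1+p^k/M^2$ matrices in all, each occurring for at most $p^k$ values of $u$. Since $k\leqslant2k-2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{CharSum} for $n=3k+1$, $k\geqslant2$]
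It remains to prove \eqref{GoalSigma}. Apply the Cauchy--Schwarz inequality twice in \eqref{SigmaY}. By \eqref{UY}, Lemmas~\ref{FirstSpacing} and~\ref{SecondSpacing}, and the assumption $M>p^{9/10}$,
\begin{align*}
\Sigma_Y&\preccurlyeq|\mathcal U_Y|^{1/2}\Big(\sum_\mu\mathcal N(\mu)^2\Big)^{1/4}\Big(\sum_\mu\mathcal M(\mu)^4\Big)^{1/4}\\
&\preccurlyeq\big(p^{k-1}Y^2\big)^{1/2}\big(p^{2k-9/5}\big)^{1/4}\big(p^6Y^{-2}\big)^{1/4}=p^{k+11/20}Y^{1/2}.
\end{align*}
Summing over dyadic $1\leqslant Y\ll P^{1/2}$ gives \eqref{GoalSigma}. This proves \eqref{GoalOne}, and $G^{1/2}p^{3/20}=q^{1/6}p^{-1/60}$.
\end{proof}

\section{Application to \texorpdfstring{$L$-functions}{L-functions}}

\begin{proof}[Proof of Theorem~\ref{Explicit}]
We may assume that $\epsilon$ is small. The primes $p$ bounded in terms of $n$ and $\epsilon$ give finitely many characters, so we may also assume that $p$ is large.

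Apply the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK} and a smooth dyadic partition of unity. Then $|L(\frac12,\chi)|$ is bounded by $O(1)$ plus a sum of $O(\log q)$ terms $N^{-1/2}|S|$, with $S$ as in section~\ref{ASection}. The assertion follows from Theorem~\ref{CharSum} on renaming $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
For each of the finitely many $n$ with $7\leqslant n\leqslant85$, Theorem~\ref{Explicit} gives \eqref{Theta} with
\[ \theta=\frac16-\frac{\eta_n}n\leqslant\frac16-\frac1{256\cdot85}<\frac16-\delta. \]
For $n\geqslant86$ we use \eqref{MilBound}. (It is stated in \cite{Mil} for $p>7$, and for $p\leqslant7$ it is contained in \cite[Theorem 1]{Mil}.) Since
\[ \frac{27}{164}+\frac7{41n}\leqslant\frac{27}{164}+\frac7{41\cdot86}=\frac16-\frac1{21156}<\frac16-\delta, \]
the proof is complete.
\end{proof}

\end{document}
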